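# Macroscopic cycles in spatial random permutations of the lattice and of Poisson points in dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give a permutation π of a box in $\mathbb Z^d$ the weight $\exp(-\sum_x|\pi(x)-x|^2/W^2)$. We prove the conjecture that, for $d\ge3$ and large fixed $W$, there are cycles whose length is proportional to the volume. The normalised cycle lengths follow the Poisson–Dirichlet law up to an error that tends to zero as $W\to\infty$, uniformly in the volume. The result holds for general positive jump weights, for free and periodic boundary conditions, and for a quenched Poisson point set in place of the lattice.

## 1. Introduction

### 1.1 The problem and previous results

Consider the random permutation of a box in $\mathbb Z^d$ with law
$$\mathbb P(\pi)\propto\exp\Big(-\sum_x|\pi(x)-x|^p/W^p\Big).\tag{1}$$
For $p=2$ this is Feynman's picture of the Bose gas [11], with the particles frozen on a lattice.

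It is conjectured that, for $d\geq3$ and large fixed $W$, macroscopic cycles persist as the box grows. Gandolfo, Ruiz and Ueltschi [13] gave numerical evidence, and Grosskinsky, Lovisolo and Ueltschi [15] observed Poisson–Dirichlet statistics. For $p=1$ see Fyodorov and Muirhead [12, Conjecture 1.16]. Drogin and Hernández [8] describe delocalisation in this class of models as a major open question, with $d=3$ out of reach of current methods.

The best previous results are as follows.

* **Frozen points.** At low density all cycles are finite, on the lattice [13, 3] and on Poisson points [2]. Dimension one is treated in [7, 8].
* **Reflection-positive weights.** Taggi [22] and Quitmann and Taggi [19, 20] proved long-range order and macroscopic loops in nearest-neighbour models. The strongest result is due to Klippel, Taggi and Wu [16]. They obtain macroscopic cycles on even tori for reflection-positive *bipartite* weights under a Green-function condition. Bipartite weights forbid jumps between sites of equal parity, so they exclude (1). For non-bipartite reflection-positive weights, [16] obtains long-range order of an open-path correlation.
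* **Other models.** If the positions are integrated out, the model is exactly solvable and its cycles are well understood [21, 6, 9]. The interchange process has infinite cycles for $d\ge5$ [10]. The recent preprint [17] on condensation of hard spheres also concerns mobile particles.

### 1.2 Results

Fix $d\ge3$ and a continuous function $\varphi:[0,\infty)\to(0,\infty)$ such that
$$\varphi(r)\le A(1+r)^{-s}\qquad\text{for some }A<\infty,\ s>3d/2 .$$
Let $L,\rho\ge1$ and $\Lambda=[0,L)^d$. Write $|x-y|$ for either the Euclidean or the torus distance on Λ. Let $X$ be either

* the lattice $\rho^{-1/d}\mathbb Z^d\cap\Lambda$, or
* a Poisson process of intensity ρ in Λ.

Given $X$, sample a permutation π of $X$ with probability
$$\frac1Z\prod_{x\in X}K(x,\pi(x)),\qquad K(x,y)=\varphi(|x-y|),\qquad Z=\operatorname{per}(K(x,y))_{x,y\in X}.$$
For any $0<p<\infty$, model (1) in a box of side $LW$ is the lattice case with $\varphi(r)=e^{-r^p}$ and $\rho=W^d$.

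Let λ be the decreasing sequence of cycle lengths divided by $|X|$, with $\lambda=0$ if $X$ is empty. Let $\mathcal W$ be the Wasserstein-1 distance for the $\ell^2$ norm. Let PD be the Poisson–Dirichlet law with parameter 1, which is the limit law of λ for uniform permutations. A PD sample has total mass 1, and a size-biased pick from it is uniform on $[0,1]$; see [4]. In particular, its squared $\ell^2$ norm has mean $1/2$.

**Theorem 1.** *For both choices of $X$ and both boundary conditions,*
$$\lim_{\rho\to\infty}\ \sup_{L\ge1}\ \mathbb E\,\mathcal W\big(\operatorname{Law}(\lambda\mid X),\mathrm{PD}\big)=0 .$$
*Consequently, for each $\varepsilon>0$ there is $\rho_0$ with the following property. For all $\rho\ge\rho_0$, $L\ge1$ and $t\in[0,1]$, the expected fraction of points in cycles of length at least $t|X|$ is within ε of $1-t$.*

Since $\rho_0$ does not depend on $L$, this proves the conjecture. Write $u\leftrightarrow v$ if $u$ and $v$ lie in the same cycle.

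**Theorem 2.** *Consider the lattice case on the torus, with $W=\rho^{1/d}$ and $LW$ an integer. For each $\varepsilon>0$ there is $W_0$ such that the following hold for $W\ge W_0$.*

1. *For all $L$ and all distinct $u,v\in X$, we have $|\mathbb P(u\leftrightarrow v)-\frac12|\le\varepsilon$.*
2. *As $L\to\infty$ with $W$ fixed, π has subsequential local limits, which are random permutations of $\mathbb Z^d$. In every such limit, the origin lies in an infinite cycle with probability at least $1-\varepsilon$.*

We do not identify the critical density or the exact limit law at fixed $W$. Compactly supported φ is not covered.

### 1.3 Method

Tamura and Zagrebnov [23] analyse the permanental measure of a Bose gas by splitting its kernel in two. One part lives on slowly varying modes. It carries the generalised condensate, can be computed explicitly, and accounts for all macroscopic randomness. The other part is a background.

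We apply this idea to the permanent $Z$. Our slow modes are the indicators of small cells, and we split entrywise rather than spectrally, so that both parts are nonnegative. Given the background jumps, the condensate part is a contingency table with explicit weights.

Reversing one jump on each edge of a path of cells creates a source and a sink. We average over paths and apply the Cauchy–Schwarz inequality. Up to small errors, this gives $Z^2\le Z_+Z_-$, where $Z_\pm$ are the partition functions with the two opposite placements of source and sink. By symmetry $Z_+=Z_-$, and $Z_+/Z$ is essentially $2\mathbb P(u\leftrightarrow v)$.

The random paths are those of Benjamini, Pemantle and Peres [5]. Second moments over such paths were used for perturbed lattices [18], for synchronisation [1], and for spin systems on the Nishimori line [14]. Expressing a loop connection through two open paths is familiar from [19, 20].

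## 2. Splitting the kernel

Fix $\sigma\in(d,2s/3)$ and put $\kappa=\min_{[0,2\sqrt d]}\varphi$. The proof has two auxiliary parameters, $h\in(0,1]$ and $\eta\in(0,\frac12]$. **Throughout, $o(1)$ denotes a quantity that tends to zero as $\rho\to\infty$ with $h,\eta$ fixed, uniformly in $L$ and in any choice of cells.** Constants $C$ may depend on $d,\varphi,h$. Constants $C_0$ depend only on $d$ and φ.

Put $M=\lceil L/h\rceil$. Divide Λ into congruent cubic cells $\Lambda_i$ with centres $\xi_i$, indexed by $V=\{1,\dots,M\}^d$. We regard $V$ as a nearest-neighbour subgraph of $\mathbb Z^d$, without periodic edges. Set
$$B_i=X\cap\Lambda_i,\qquad n_i=|B_i|,\qquad n=\rho(L/M)^d\ge\rho(h/2)^d .$$
For both choices of $X$, with the convention $0/0=0$,
$$\mathbb E\sum_i\Big|\frac{n_i}{|X|}-\frac1{|V|}\Big|\le\frac2{n|V|}\sum_i\mathbb E|n_i-n|=o(1).\tag{2}$$

### 2.1 Flat jumps

Let $T_{ij}=T_{ji}>0$ be the infimum of $K$ on $\Lambda_i\times\Lambda_j$. Write
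$$K=K^\flat+K^\sharp,\qquad K^\flat=T_{ij}\text{ on }\Lambda_i\times\Lambda_j .$$
Since φ is uniformly continuous and $\sigma<s$, there are $\delta_h>0$, tending to zero with $h$, such that
$$0\le K^\sharp(x,y)\le\delta_h(1+|x-y|)^{-\sigma}.$$

Given π, mark each jump $x\to\pi(x)$ independently as *flat* with probability $K^\flat/K$. Thus a flat jump has weight $K^\flat$ and a non-flat jump has weight $K^\sharp$.

Let $N_{ij}$ be the number of flat jumps from cell $i$ to cell $j$. Let $r_i$ and $c_i$ be the row and column sums of $N$. Define
$$\theta_i=\frac{2n_i-r_i-c_i}{n_i}\quad(\theta_i=2\text{ if }n_i=0),\qquad\bar\theta_i=\mathbb E\theta_i .$$

**Lemma 3.** *There are $\varepsilon_h$, tending to zero with $h$, such that $|V|^{-1}\sum_i\bar\theta_i\le\varepsilon_h+o(1)$. In the setting of Theorem 2, the jump out of any given point is non-flat with probability at most $\varepsilon_h/2$, and the same holds for the jump into it.*

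*Proof.* For $\delta>0$ let $K_\delta(x,y)=\min\{K(x,y),\delta(1+|x-y|)^{-\sigma}\}$. We show that
$$\mathbb E\,\frac1{|X|}\sum_x\frac{K_\delta(x,\pi(x))}{K(x,\pi(x))}\le\frac{C_0}{\log(1+1/\delta)}.\tag{3}$$
Select each jump independently with probability $K_\delta/K$, and let $Y$ be the number selected. Then
$$\mathbb E[(1+1/\delta)^Y\mid X]=\operatorname{per}(K+K_\delta/\delta)/Z .$$

The numerator is at most the product of the row sums, and hence at most the mean row sum to the power $|X|$. To bound $Z$, divide Λ into $\lceil L\rceil^d$ equal cubes and keep only the permutations that preserve each cube. The bound $k!\ge(k/e)^k$ and convexity of $k\log k$ give
$$Z\ge\big(\kappa|X|/(e(2L)^d)\big)^{|X|}.$$
For nonempty $X$, Jensen's inequality now gives
$$\mathbb E\Big[\frac Y{|X|}\,\Big|\,X\Big]\log(1+1/\delta)\le\log(C_0S_X)\le C_0S_X,\qquad S_X=\frac{L^d}{|X|^2}\sum_{x,y\in X}(1+|x-y|)^{-\sigma}.$$

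On the lattice, $S_X\le C_0$. In the Poisson case, $\mathbb E[S_X\mid|X|]\le L^d/|X|+C_0$ and $\mathbb E[L^d/|X|;X\ne\emptyset]\le2/\rho$. This proves (3).

Since $K^\sharp\le K_{\delta_h}$, the first claim follows from (2) and (3), with $\varepsilon_h=2C_0/\log(1+1/\delta_h)$. The second follows from (3), translation invariance of the law of π, and its invariance under $\pi\mapsto\pi^{-1}$. ∎

### 2.2 Configurations with two open paths

Let $u\ne v$ be points of $X$, and let $u^*,v^*$ be extra copies of them at the same positions. A *$(u,v)$-configuration* is a bijection
$$(X\setminus\{v\})\cup\{u^*\}\longrightarrow(X\setminus\{u\})\cup\{v^*\}.$$
Its weight is the product of $K$ over its jumps. We mark the jumps and define $N$ as before.

Such a bijection consists of cycles and two disjoint paths from $\{u,u^*\}$ to $\{v,v^*\}$. Reverse the path that starts at $u^*$, and identify each copy with its original. The result is a permutation with $u\leftrightarrow v$. Each such permutation arises exactly twice, according to which path ends at $v^*$. Since $K$ is symmetric, the total weight of the $(u,v)$-configurations is $2Z\,\mathbb P(u\leftrightarrow v\mid X)$.

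For $a\in V$, let $\mathbf x_a=(|O\cap B_a|/n_a)_O$, a vector indexed by the cycles $O$ of π. Put
$$q_{ab}=\mathbb E\langle\mathbf x_a,\mathbf x_b\rangle .$$

For $a\ne b$, define a finite measure $\nu_{ab}$ as follows. Sample $X$, choose $u\in B_a$ and $v\in B_b$ uniformly, and give each marked $(u,v)$-configuration its weight divided by $Z$. If $B_a$ or $B_b$ is empty, assign no mass.

The total mass of $\nu_{ab}$ is $2q_{ab}\le2$. Moreover,
$$\nu_{ab}(\mathcal E)\le2\,\mathbb P(\mathcal E)\tag{4}$$
for every event $\mathcal E$ determined by $X$ and the unoriented, unmarked jumps.

## 3. Cells with few flat jumps are sparse

Put $m=\lceil n^{1/4}\rceil$. For an integer matrix $N$, define
$$\begin{aligned}D(N)&=\{i:\min(N_{ij},N_{ji})<m\text{ for some neighbour }j\text{ of }i\},\\ \tilde D(N)&=\{i:\min(N_{ij},N_{ji})\le m\text{ for some neighbour }j\text{ of }i\}.\end{aligned}$$
For $S\subset V$, let $S^+$ be the set of points of $V$ within $\ell^\infty$-distance 1 of $S$.

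Call a random set $D\subset V$ *sparse* under a measure μ if there is $\zeta=o(1)$ such that
$$\mu(S\subset D)\le\zeta^{|S|}\qquad\text{for all nonempty }S\subset V.$$
We use three elementary facts.

* A union of two sparse sets is sparse. Indeed, one of them must contain at least half of $S$, and $S$ has $2^{|S|}$ subsets.
* If $D$ is sparse, so is $D^+$. There are at most $3^{d|S|}$ ways to assign a nearby point of $D$ to each point of $S$, and each assignment uses at least $|S|/3^d$ points.
* It suffices to check sets $S$ whose cell centres are separated by a fixed distance. Every $S$ contains such a subset of size at least $|S|/C$.

**Proposition 4.** *The set $\tilde D(N)$ is sparse under $\mathbb P$ and under $\nu_{ab}$.*

The proof needs a bound on minors. For $P,Q\subset X$ with $|P|=|Q|=k$, let $Z_{P,Q}$ be the permanent of $K$ with rows $P$ and columns $Q$ deleted. Write $P_i=|P\cap B_i|$ and $Q_i=|Q\cap B_i|$.

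**Lemma 5.** $\displaystyle Z_{P,Q}\le(4/\kappa)^k\,Z\prod_i(P_i!\,Q_i!)^{-1/2}$.

*Proof.* Put $I=P\cap Q$ and $\Delta=P\triangle Q$, and write $Z_S=Z_{S,S}$. A path-switching argument gives
$$Z_{P,Q}Z_{Q,P}\le\sum_{S\subset\Delta}Z_{I\cup S}\,Z_{I\cup(\Delta\setminus S)}.\tag{5}$$

To see this, regard a term on the left as a pair of matchings between a row copy and a column copy of $X$. Orient the first matching from rows to columns and the second from columns to rows. In their union, both copies of a point of $Q\setminus P$ are sources, and both copies of a point of $P\setminus Q$ are sinks. Every other non-isolated vertex has one incoming and one outgoing edge.

The maximal open paths are therefore the edges of a 2-regular bipartite multigraph on Δ. Choose a perfect matching of this multigraph by a rule that depends only on the unoriented union. Exchange the two original matchings along the chosen paths.

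Before the exchange, the two copies of each $x\in\Delta$ were covered by different matchings. Exactly one copy is affected, so afterwards both are covered by the same matching. The new pair is thus a term on the right of (5), with the same weight. The unoriented union is unchanged, so the exchange can be undone. This proves (5).

By filling deleted points with permutations inside their cells, we get
$$Z\ge Z_S\,\kappa^{|S|}\prod_i|S\cap B_i|!\qquad(S\subset X).$$
In a term of (5), the two deleted sets meet $B_i$ in $\alpha$ and $\alpha'$ points, where $\alpha+\alpha'=P_i+Q_i$. Hence $\alpha!\,\alpha'!\ge2^{-P_i-Q_i}P_i!\,Q_i!$. There are at most $4^k$ terms, and $Z_{P,Q}=Z_{Q,P}$. Therefore
$$Z_{P,Q}^2\le(16/\kappa^2)^kZ^2\Big/\prod_iP_i!\,Q_i!.\qquad∎$$

*Proof of Proposition 4.*

**Step 1: the point set.** Put $g_{ij}=(1+|\xi_i-\xi_j|)^{-\sigma}$. Choose $G$, independent of $L$, with $\sum_jg_{ij}\le G$ for all $i$. Call $i$ *regular* if
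$$n_i\ge n/2\qquad\text{and}\qquad\sum_jg_{ij}n_j\le3Gn .$$
On the lattice, every cell is regular for large ρ.

In the Poisson case, the first condition fails independently in different cells, with probability $o(1)$. Suppose the second fails throughout $S$, and put $f_j=G^{-1}\sum_{i\in S}g_{ij}\in[0,1]$. Then $\sum_jf_jn_j>3n|S|$, whereas
$$\mathbb E\exp\Big(\sum_jf_jn_j\Big)\le e^{(e-1)n|S|}.$$
This event therefore has probability at most $e^{-n|S|}$. So the irregular cells are sparse.

**Step 2: long jumps.** Call a jump *long* if its length exceeds a constant $R$, to be chosen, and *short* otherwise. Since $s>3\sigma/2$, a long jump from cell $i$ to cell $j$ has weight at most $\tau_Rg_{ij}^{3/2}$, where $\tau_R\to0$ as $R\to\infty$.

Fix $X$ and a nonempty set $S$ of regular cells. Put $k_0=\lceil n/8\rceil$ and $k=k_0|S|$. Let $P$ consist of $k_0$ points from each cell of $S$. For an injection $f:P\to X$ with image $Q$,
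$$\mathbb P(\pi|_P=f\mid X)=\frac{Z_{P,Q}}Z\prod_{x\in P}K(x,f(x)).$$

We have $\prod_i(P_i!)^{-1/2}\le(8e/n)^{k/2}$. Put $\beta_j=n\sum_{i\in S}g_{ij}$, and let $i(x)$ be the cell of $x$. The inequality $1/Q_j!\le e^{\beta_j}\beta_j^{-Q_j}$ gives
$$\prod_j(Q_j!)^{-1/2}\le e^{Gn|S|/2}\prod_{x\in P}\big(n\,g_{i(x),i(f(x))}\big)^{-1/2}.$$

Apply Lemma 5 and sum over all $f$ that consist of long jumps. For $x\in P\cap B_i$, the sum over $f(x)$ contributes at most
$$\sum_jn_j\,\tau_R\,g_{ij}^{3/2}(ng_{ij})^{-1/2}\le3G\tau_R\sqrt n .$$
There are at most $2^{3Gn|S|}$ choices of $P$. Thus the conditional probability that at least $n/8$ long jumps start in every cell of $S$ is at most
$$\Big[2^{3Gn}e^{Gn/2}\big(12G\sqrt{8e}\,\tau_R/\kappa\big)^{k_0}\Big]^{|S|}.$$
Fix $R$, depending only on $d,\varphi,h$, so that this is at most $e^{-n|S|}$. By the symmetry $\pi\mapsto\pi^{-1}$, the same bound holds for long jumps that end in the cells.

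Call a cell *tame* if it is regular and contains fewer than $n/4$ endpoints of long jumps, counted with multiplicity. The cells that are not tame are sparse under $\mathbb P$. By (4), they are also sparse under $\nu_{ab}$.

**Step 3: jumps between neighbouring cells.** This step applies equally to permutations and to $(u,v)$-configurations, with $X,u,v$ fixed. Let $J_{ij}$ count all jumps from cell $i$ to cell $j$. Fix a unit lattice vector $\mathbf e$. We claim that the set
$$\{i:\ i\text{ and }i+\mathbf e\text{ are tame, and }J_{i,i+\mathbf e}\le\sqrt n\}\tag{6}$$
is sparse.

Put $R_1=R+2\sqrt d$. Let $S$ be a set of regular cells whose centres are more than $2R_1$ apart. Consider a configuration in which $S$ is contained in (6).

For large $n$, at least $n/5$ short jumps start in each tame cell, and at least $n/5$ end there. For each $i\in S$, choose a short jump $x\to x'$ starting in cell $i$, and a different short jump $y'\to y$ ending in cell $i+\mathbf e$. There are at least $n^2/30$ choices. Replace these jumps by $x\to y$ and $y'\to x'$.

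All four points lie within $R_1$ of $\xi_i$. Hence the replacements for different $i$ do not interfere, and each multiplies the weight by at least $1/C$.

To undo a replacement, it suffices to specify $x$ and $y'$. There are at most $\sqrt n+2$ choices for $x$, since it now jumps from cell $i$ to cell $i+\mathbf e$. By regularity, there are at most $Cn$ choices for $y'$. Double counting shows that the configurations under consideration carry at most a fraction $(C/\sqrt n)^{|S|}$ of the total weight. The claim follows.

**Step 4: marks.** Given the unmarked configuration, jumps between neighbouring cells are flat independently, each with probability at least $\kappa/A$. Since $m=o(\sqrt n)$, the set
$$\{i:J_{i,i+\mathbf e}>\sqrt n,\ N_{i,i+\mathbf e}\le m\}\tag{7}$$
is sparse.

Let $E$ be the union of the cells that are not tame and of the sets (6) and (7) over all $2d$ directions. Then $E$ is sparse and $\tilde D(N)\subset E^+$. ∎

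## 4. Random paths and detours

Fix distinct $a,b\in V$. In set operations, a path is identified with its vertex set. Define
$$\Phi(\Gamma,\Gamma')=\sum_{i\in\Gamma,\ j\in\Gamma'}e^{-|i-j|_\infty}\ \ge\ |\Gamma\cap\Gamma'| .$$

We use the following result.

**Theorem (Benjamini–Pemantle–Peres [5, Theorem 1.3]).** *There is a random infinite path in $\mathbb Z^3$, starting at $0$ and with steps in $\{\mathbf e_1,\mathbf e_2,\mathbf e_3\}$, such that the number of edges shared by two independent copies has an exponential tail.*

**Lemma 6.** *There is $t_0>0$, depending only on $d$, with the following property. There is a random simple path Γ from $a$ to $b$ in $V$ such that $\mathbb E e^{t_0\Phi(\Gamma,\Gamma')}\le2$, where $\Gamma'$ is an independent copy.*

*Proof.* For random finite sets $E,F$, sampled independently, and $t>0$, put
$$[E,F]=\mathbb Ee^{t|E\cap F|}=\sum_S(e^t-1)^{|S|}\,\mathbb P(S\subset E)\,\mathbb P(S\subset F).$$
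Here $[E,E]$ refers to two independent copies of $E$. By Cauchy–Schwarz, $[E,F]^2\le[E,E][F,F]$.

Call $E$ *elementary* if $[E,E]\le2$. Deterministic injections preserve this property. Fix $t$ so small that single points are elementary and the shared-edge count in the cited theorem has exponential moment at most 2 at $t$. The first $k$ steps of that path are then covered by four elementary sets: the origin and, for each of the three directions, the set of endpoints of steps in that direction.

Apply the injection $(x_1,x_2,x_3)\mapsto(x_1+x_2+x_3,x_2,x_3)$. Replace each diagonal step by a step $\mathbf e_1$ followed by a transverse step. This gives a lattice path in $[0,k]^3$ from $0$ to the plane $x_1=k$. Adjoin its mirror image in that plane. We obtain a connected subset of $[0,2k]\times[0,k]^2$ that contains $0$ and $2k\mathbf e_1$ and is covered by 16 elementary sets.

Suppose two points of $V$ differ by $2k$ in one coordinate and agree in the others. Then $k\le(M-1)/2$, so a suitably oriented copy of this set joins them inside $V$. Change the coordinates of $a$ to those of $b$ one at a time, adding one step whenever parity requires it. The resulting connected set is covered by at most $17d$ elementary sets $E_\alpha$. Choose a simple path Γ from $a$ to $b$ inside it. Then
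$$\Phi(\Gamma,\Gamma')\le\sum_{\alpha,\alpha'}\sum_{y\in\mathbb Z^d}e^{-|y|_\infty}|E_\alpha\cap(E'_{\alpha'}+y)|.$$
Each $[E_\alpha,E_{\alpha'}+y]$ is at most 2. Convexity of the exponential gives the claim, with $t_0=t/\big((17d)^2\sum_ye^{-|y|_\infty}\big)$. ∎

Call a subset of $V$ *linked* if it is connected under the relation $|i-j|_\infty\le2$. The number of linked sets of size $k$ containing a given point is at most $C_0^k$.

The *clusters* of $D\subset V$ are its maximal linked subsets. For distinct clusters $Q,Q'$, the sets $Q^+$ and $Q'^+$ are disjoint. Let $H(\Gamma,D)$ be the union of the clusters that meet Γ.

With $H=H(\Gamma,D)$, let $\Psi(\Gamma,D)$ be the first simple path from $a$ to $b$ in $(\Gamma\cup H^+)\setminus H$, in some fixed ordering of paths. If there is no such path, $\Psi(\Gamma,D)$ is undefined. This path avoids $D$, and it depends on $D$ only through $H(\Gamma,D)$.

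**Lemma 7.** *Suppose that every cluster $Q$ of $D$ has $\ell^\infty$-distance greater than $2|Q|$ from $\{a,b\}$. Then $\Psi(\Gamma,D)$ is defined for every simple path Γ from $a$ to $b$.*

*Proof.* We use a parity argument in the style of Timár [24]. The bounding box of a cluster $Q$ has $\ell^\infty$-diameter less than $2|Q|$, and $2|Q|<M-1$. So it contains neither $a$ nor $b$, and it does not span $V$ in any direction. Its complement in $V$ is a union of slabs, with at least one in each coordinate direction, and is therefore connected. Hence some path $\Gamma_Q$ from $a$ to $b$ avoids $Q$.

Work with edge sets modulo 2. The cycle $\Gamma+\Gamma_Q$ is the boundary of a set of unit squares in $V$. Let $\Sigma_Q$ consist of those squares in this set that have a vertex in $Q$. Then $\Gamma+\partial\Sigma_Q$ has no edge incident to $Q$. The squares of $\Sigma_Q$ lie in $Q^+$ and touch no other cluster.

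Sum over the clusters in $H$. The edge set $\Gamma+\sum_Q\partial\Sigma_Q$ lies in $(\Gamma\cup H^+)\setminus H$. Its only vertices of odd degree are $a$ and $b$, so it contains a path between them. ∎

## 5. The main inequality

**Proposition 8.** *For $a\ne b$,*
$$2q_{ab}\ge(1-\eta)^2\,\mathbb P(\theta_a\le\eta,\ \theta_b\le\eta)-o(1).$$

*Proof.*

**Step 1: three measures on tables.** Let ω be the set of non-flat jumps. It is a partial injection of $X$, with weight $K^\sharp(\omega)=\prod_{(x,y)\in\omega}K^\sharp(x,y)$.

For any partial injection ω, let $r_i$ count the points of $B_i$ at which no jump of ω starts. Let $c_i$ count those at which none ends. This agrees with the earlier notation and determines each $\theta_i$. Let $\mathcal G$ be the condition $\theta_a,\theta_b\le\eta$. Under $\mathcal G$,
$$r_i,c_i\ge(1-\eta)n_i>0\qquad(i=a,b).$$

Put
$$w(N)=\prod_{i,j}\frac{T_{ij}^{N_{ij}}}{N_{ij}!},$$
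with $w(N)=0$ if an entry is negative. For $\iota\in\{-1,0,1\}$, let $\mathcal T_\iota(\omega)$ be the set of nonnegative integer matrices with
$$\text{row sums }\ r+\iota(\mathbf 1_a-\mathbf 1_b),\qquad\text{column sums }\ c-\iota(\mathbf 1_a-\mathbf 1_b).$$
Define $\mu_\iota$ by sampling $X$ and assigning the mass
$$Z^{-1}K^\sharp(\omega)\Big(\prod_ir_i!\,c_i!\Big)w(N)\tag{8}$$
to each pair $(\omega,N)$ with ω satisfying $\mathcal G$ and $N\in\mathcal T_\iota(\omega)$.

There are $\prod_ir_i!\,c_i!/\prod_{i,j}N_{ij}!$ ways to complete ω to a permutation by flat jumps with table $N\in\mathcal T_0(\omega)$. So $\mu_0$ is the law of $(X,\omega,N)$ restricted to $\mathcal G$.

Reversing ω and transposing $N$ exchanges $\mu_1$ and $\mu_{-1}$. Let $z$ be their common total mass.

Next we compare $\mu_1$ with $\nu_{ab}$. Fix ω satisfying $\mathcal G$ and $N\in\mathcal T_1(\omega)$. Choose $u\in B_a$ at which no jump of ω ends, and $v\in B_b$ at which none starts. There are $c_ar_b$ choices. For each choice, the flat completions of ω to a $(u,v)$-configuration with table $N$ have total weight
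$$K^\sharp(\omega)\Big(\prod_ir_i!\,c_i!\Big)w(N)\,\frac{(r_a+1)(c_b+1)}{c_ar_b}.$$
Their combined $\nu_{ab}$-mass is therefore (8) multiplied by
$$\frac{(r_a+1)(c_b+1)}{n_an_b}\ge(1-\eta)^2.$$
Thus $\mu_1\le(1-\eta)^{-2}\nu_{ab}$ on events determined by $N$. In particular,
$$z\le2q_{ab}/(1-\eta)^2\le8.\tag{9}$$
By Proposition 4, $\tilde D(N)$ is sparse under $\mu_1$. It is invariant under transposition, so it is also sparse under $\mu_{-1}$.

**Step 2: the first moment.** For a simple path γ from $a$ to $b$, let $F_\gamma$ be the matrix with entries $+1$ at $(i,j)$ and $-1$ at $(j,i)$ for each step $i\to j$ of γ, and zero elsewhere. Its row sums are $\mathbf 1_a-\mathbf 1_b$, and its column sums are the negatives of these.

With Γ as in Lemma 6, put
$$\psi(\gamma\mid N)=\mathbb P_\Gamma\big(\Psi(\Gamma,D(N))=\gamma\big),\qquad I=\int\sum_\gamma\psi(\gamma\mid N)\,d\mu_0 .$$
By Proposition 4, the $\mathbb P$-probability that $D(N)$ violates the hypothesis of Lemma 7 is at most
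$$\sum_{k\ge1}2(4k+1)^d(C_0\zeta)^k=o(1).$$
Hence
$$I\ge\mathbb P(\mathcal G)-o(1).\tag{10}$$

If $\psi(\gamma\mid N)>0$, then γ avoids $D(N)$. So every entry of $N$ on the support of $F_\gamma$ is at least $m$. In particular, $N\in\mathcal T_0$ implies $N^+=N+F_\gamma\in\mathcal T_1$. Changing variables gives
$$I=\int\frac{\chi(N^+)}{w(N^+)}\,d\mu_1,\qquad\chi(N^+)=\sum_\gamma w(N^+-F_\gamma)\,\psi(\gamma\mid N^+-F_\gamma).$$
By Cauchy–Schwarz,
$$I^2\le z\int(\chi/w)^2\,d\mu_1.\tag{11}$$

**Step 3: passing from $\mu_1$ to $\mu_{-1}$.** Consider a nonzero term of $\chi(N^+)^2$, indexed by $(\gamma,\gamma')$. Write $F=F_\gamma$ and $F'=F_{\gamma'}$, and set
$$N=N^+-F,\qquad N'=N^+-F',\qquad N^-=N^+-F-F' .$$
We claim that $N^-\ge0$, so that $N^-\in\mathcal T_{-1}$, and that
$$w(N)\,w(N')\le e^{2|\gamma\cap\gamma'|/m}\,w(N^+)\,w(N^-).\tag{12}$$

The powers of $T$ agree on the two sides, because $N+N'=N^++N^-$. We compare the factorials entry by entry.

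* If $F$ or $F'$ vanishes at the entry, the values of $N^+,N^-$ are those of $N,N'$ in some order. The ratio is 1.
* If $F=F'\ne0$, then $N=N'=k\ge m$, and $N^+,N^-$ take the values $k+1,k-1$. The ratio is $1+1/k\le e^{1/m}$.
* If $F=-F'\ne0$, then $N^+=N^-=k$, and $N,N'$ take the values $k+1,k-1$. The ratio is $k/(k+1)\le1$.

In each case the entry of $N^-$ is nonnegative. The second case occurs for at most $2|\gamma\cap\gamma'|$ entries. This proves (12).

Use $N^-$ as the summation variable, and write out both factors ψ using independent paths $\Gamma,\Gamma'$. We obtain
$$\int(\chi/w)^2\,d\mu_1\le\mathbb E_{\Gamma,\Gamma'}\int\sum_{(\gamma,\gamma')}e^{2|\gamma\cap\gamma'|/m}\,d\mu_{-1}.\tag{13}$$
For given $N^-,\Gamma,\Gamma'$, the sum in (13) runs over the solutions of
$$\gamma=\Psi\big(\Gamma,D(N^-+F_{\gamma'})\big),\qquad\gamma'=\Psi\big(\Gamma',D(N^-+F_\gamma)\big).\tag{14}$$

**Step 4: counting the solutions.** Fix $N^-,\Gamma,\Gamma'$, and put
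$$\tilde D=\tilde D(N^-),\qquad H=H(\Gamma,\tilde D),\qquad U=\Gamma\cup H^+ .$$
Define $H'$ and $U'$ in the same way from $\Gamma'$.

Adding $F_\gamma$ or $F_{\gamma'}$ changes each entry by at most 1. So both sets $D(\cdot)$ in (14) are contained in $\tilde D$. It follows that $\gamma\subset U$ and $\gamma'\subset U'$. It also follows that γ is determined by $D(N^-+F_{\gamma'})\cap H$.

The sets $D(N^-+F_{\gamma'})$ and $D(N^-)$ agree outside $\gamma'\subset U'$. Hence there are at most $2^{|H\cap U'|}$ possibilities for γ. By (14), γ determines $\gamma'$.

Call a linked set $Q$ a *bridge* if $Q^+$ meets both Γ and $\Gamma'$. Let $\mathcal B$ be the family of clusters of $\tilde D$ that are bridges. Since distinct clusters have disjoint neighbourhoods,
$$H\cap U'\subset\bigcup_{Q\in\mathcal B}Q,\qquad U\cap U'\subset(\Gamma\cap\Gamma')\cup\bigcup_{Q\in\mathcal B}Q^+ .$$
Put $\beta=2\exp(2\cdot3^d)$ and $\Phi=\Phi(\Gamma,\Gamma')$. The sum in (13) is then at most
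$$e^{2\Phi/m}\prod_{Q\in\mathcal B}\beta^{|Q|}.$$

**Step 5: integration.** Sum over the possible nonempty values of $\mathcal B$, each of which is a family of disjoint bridges. Sparseness under $\mu_{-1}$ gives
$$\int\prod_{Q\in\mathcal B}\beta^{|Q|}\,d\mu_{-1}\le z+\exp\Big(\sum_{Q\text{ bridge}}(\beta\zeta)^{|Q|}\Big)-1 .$$
If $i,j\in Q^+$, then $|i-j|_\infty\le2|Q|$. Therefore
$$\sum_{Q\text{ bridge}}(\beta\zeta)^{|Q|}\le\sum_{i\in\Gamma,\,j\in\Gamma'}e^{-|i-j|_\infty}\sum_{Q\text{ linked},\ i\in Q^+}(e^2\beta\zeta)^{|Q|}\le\zeta'\Phi$$
for a deterministic $\zeta'=o(1)$.

By Lemma 6 and Jensen's inequality, $\mathbb Ee^{t\Phi}\le2^{t/t_0}$ for $0\le t\le t_0$. Since $m\to\infty$ and $z\le8$, the right side of (13) is at most
$$\mathbb E\big[e^{2\Phi/m}(z+e^{\zeta'\Phi}-1)\big]=z+o(1).$$
Now (11) gives $I\le z+o(1)$. Together with (9) and (10), this proves the proposition. ∎

## 6. Proofs of the theorems

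Write $\mathbf x^\downarrow$ for the decreasing rearrangement of a nonnegative vector, padded with zeros. Rearrangement is a contraction for the $\ell^2$ norm $\|\cdot\|$.

**Lemma 9.** *For every $a\in V$,*
$$\mathbb E\,\mathcal W\big(\operatorname{Law}(\mathbf x_a^\downarrow\mid X),\mathrm{PD}\big)\le6\bar\theta_a+o(1),\qquad|q_{aa}-\tfrac12|\le12\bar\theta_a+o(1).$$

*Proof.* Let $X_a$ be the set of the $r_a$ points of $B_a$ whose outgoing jump is flat. For a permutation τ of $X_a$, replace π by $\pi\circ\tau$, keeping each mark attached to its starting point. This preserves both $X_a$ and the weight. It composes the first-return permutation of π on $X_a$ with τ. Given $X$ and $X_a$, the first-return permutation is therefore uniform.

Its normalised cycle lengths form the vector $\mathbf y_a=(|O\cap X_a|/r_a)_O$, and
$$\|\mathbf x_a-\mathbf y_a\|\le\|\mathbf x_a-\mathbf y_a\|_1\le2\theta_a .$$
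The conditional law of $\mathbf y_a^\downarrow$ is within $o(1)$ of PD if $r_a\ge n/4$, and it is always within 2. Moreover,
$$\mathbb P(r_a<n/4)\le\mathbb P(n_a<n/2)+\mathbb P(\theta_a>\tfrac12)\le2\bar\theta_a+o(1).$$
This proves the first bound. The second follows because $\|\cdot\|^2$ is 2-Lipschitz on the unit ball and has mean $1/2$ under PD. ∎

**Proof of Theorem 1.** For $a\ne b$, Proposition 8 and Markov's inequality give
$$2q_{ab}\ge1-2\eta-(\bar\theta_a+\bar\theta_b)/\eta-o(1).$$
Using Lemma 9 and $\eta\le\frac12$, we obtain
$$\mathbb E\|\mathbf x_a-\mathbf x_b\|^2=q_{aa}+q_{bb}-2q_{ab}\le2\eta+7(\bar\theta_a+\bar\theta_b)/\eta+o(1).\tag{15}$$
This bound is trivial for $a=b$.

The sequence λ is the decreasing rearrangement of $\mathbf x=\sum_b(n_b/|X|)\mathbf x_b$. By (2),
$$\mathbb E\|\mathbf x-\mathbf x_a\|\le|V|^{-1}\sum_b\mathbb E\|\mathbf x_b-\mathbf x_a\|+o(1).$$
Average over $a$, and apply (15), Jensen's inequality, and Lemmas 3 and 9. The result is
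$$\mathbb E\,\mathcal W\big(\operatorname{Law}(\lambda\mid X),\mathrm{PD}\big)\le(2\eta+14\varepsilon_h/\eta)^{1/2}+6\varepsilon_h+o(1),$$
uniformly in $L$. The left side does not depend on $h$ or η. Let $\rho\to\infty$, then $h\to0$, and then $\eta\to0$. This proves the first assertion.

For the second, take any sequence of parameters with $\rho\to\infty$. Then λ converges in law to PD in $\ell^2$. The limit has total mass 1, so Scheffé's lemma upgrades the convergence to $\ell^1$. A size-biased pick from λ therefore converges to the uniform law on $[0,1]$. The limiting distribution function is continuous, so the distribution functions converge uniformly. ∎

**Proof of Theorem 2.** Here $\bar\theta_a\le\varepsilon_h$ for every $a$, by Lemma 3. Lemma 9 and (15) give, for all $a,b$,
$$|q_{ab}-\tfrac12|\le12\varepsilon_h+\eta+7\varepsilon_h/\eta+o(1).$$

Let $u,u'\in B_a$ and $v,v'\in B_b$ be four distinct points. With probability at least $1-4\varepsilon_h$, all jumps that touch them are flat. On that event, conjugation by $(u\,u')(v\,v')$ is a weight-preserving involution of marked permutations. It exchanges the events $u\leftrightarrow v$ and $u'\leftrightarrow v'$. Thus
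$$|\mathbb P(u\leftrightarrow v)-\mathbb P(u'\leftrightarrow v')|\le4\varepsilon_h .$$
Average over $u'$ and $v'$. Coincidences among the four points contribute $O(1/n)$, so
$$|\mathbb P(u\leftrightarrow v)-q_{ab}|\le4\varepsilon_h+o(1).$$
Choosing η small, then $h$ small, and then $W$ large proves part 1.

For part 2, fix $W$ and identify $X$ with a centred box in $\mathbb Z^d$. For each $\delta>0$, we have $K_\delta(x,y)=K(x,y)$ whenever $|x-y|$ is large enough. Hence (3) and translation invariance show that $\pi(u)$ and $\pi^{-1}(u)$ are tight for each fixed $u$ as $L\to\infty$. The pair $(\pi,\pi^{-1})$ therefore has subsequential limits in the product topology, and each limit is a pair of mutually inverse maps of $\mathbb Z^d$.

By Theorem 1 and translation invariance, for large $W$ and all $L$, the cycle of the origin has length less than $\varepsilon|X|/2$ with probability at most ε. For fixed $k$, the event that this cycle has length at most $k$ is open. Its probability in any limit is thus at most ε. Letting $k\to\infty$ completes the proof. ∎
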